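# Sato's conjecture and the henselian Gersten conjecture for semistable schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a semistable scheme over a discrete valuation ring of mixed characteristic (0,p). We prove that Bloch's cycle complex modulo pᵉ on X_ét is Sato's p-adic étale Tate twist, in every weight and dimension and for every p. This is the étale part of Sato's 2007 conjecture. We also prove Gersten's conjecture with finite coefficients for the henselian local rings of strictly semistable schemes. Both results follow from a vanishing theorem for sheaves with transfers on the generic fibre.

## 1. Introduction

Let V be a discrete valuation ring with uniformizer π, fraction field K of characteristic 0, and perfect residue field of characteristic p. Put

$$S_r=\operatorname{Spec}V[t_1,\dots,t_r]/(t_1\cdots t_r-\pi).$$

A separated V-scheme X of finite type is *strictly semistable* if X_K is smooth and every point of the special fibre Y has an open neighbourhood that is smooth over some S_r. It is *semistable* if this holds étale locally. Write j: X_K → X, ι: Y → X and ε: X_ét → X_Nis.

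Let Z(n) be Bloch's cycle complex, indexed so that Hᵃ(X,Z(n)) = CHⁿ(X,2n−a). On henselizations and their localizations, these groups are defined as colimits over étale neighbourhoods.

### The problems

Sato [Sa] constructed complexes 𝔗ₑ(n) on X_ét that play the role of μ_{pᵉ}^{⊗n} in arithmetic duality. He conjectured [Sa, Conjecture 1.4.1(1)] that

$$\mathbf Z/p^e(n)_{\text{ét}}\simeq\mathfrak T_e(n).$$

The difficulty is that 𝔗ₑ(n) lies in degrees ≤ n, whereas the evident bound for Z(n) is 2n. This is tied to Gersten's conjecture for the local rings of X, which are ramified wherever two branches of Y meet.

### Previous results

- **Smooth X.** Gersten's conjecture for K-theory with finite coefficients follows from Gillet–Levine [GiL], Gillet [Gi] and Geisser–Levine [GeL]. Geisser [Ge] proved the motivic statements, including the comparison with 𝔗ₑ(n). Bouis–Kundu [BK] proved the Beilinson–Lichtenbaum comparison for smooth schemes over arbitrary valuation rings.
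- **Semistable X.** Zhong [Zh] compared the two complexes in degrees ≤ n, and deduced Sato's conjecture *assuming* a Gersten injectivity conjecture. Bhatt–Mathew [BM] identified 𝔗ₑ(n) with syntomic cohomology. Lüders [Lü] and Sakagaito [Sk1, Sk2] proved special cases of Gersten-type conjectures, including étale cohomology of two-dimensional henselian rings.
- **Arbitrary regular local rings.** Li [Li] proved exactness at the first two terms of the Gersten complex for K₂. Chen–Ding [CD] proved CHⁿ(R) = 0 for n > 0, assuming the resolution of singularities announced in December 2026. That is the single degree a = 2n of Theorem A(1) below.
- **Counterexamples.** Gersten's conjecture is false for general ramified rings. Feld [Fe] disproved it with Z/3-coefficients for the complete regular ring V[[x,y]]/(3+x²−y³), where 3 is a uniformizer of V. An integral counterexample is given in [OA].

### New results

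**Theorem A.** *Let X be semistable, n ≥ 0 and e ≥ 1.*

1. *The complex Z(n)_ét is acyclic in degrees > n. If X is strictly semistable, so is Z(n)_Nis.*
2. *There is an isomorphism Z/pᵉ(n)_ét ≃ 𝔗ₑ(n).*
3. *If X is strictly semistable, then Z/pᵉ(n)_Nis ≃ τ_{≤n}Rε_\*𝔗ₑ(n).*

**Theorem B.** *Let R be the henselization of a local ring of a strictly semistable scheme, and let F be its fraction field. For all q ≥ 0 and all m ≥ 2, the sequence*

$$0\to K_q(R;\mathbf Z/m)\to K_q(F;\mathbf Z/m)\to\bigoplus_{\operatorname{ht}\mathfrak q=1}K_{q-1}(k(\mathfrak q);\mathbf Z/m)\to\bigoplus_{\operatorname{ht}\mathfrak q=2}K_{q-2}(k(\mathfrak q);\mathbf Z/m)\to\cdots$$

*is exact. The same holds for motivic cohomology with Z/pᵉ-coefficients, and for étale cohomology with coefficients μ_m^{⊗n} when p ∤ m. The Gersten complex of integral Milnor K-theory is exact in every positive codimension.*

The sheafified Gersten complexes have acyclic terms on X_Nis. So for strictly semistable X we obtain the Bloch–Quillen formulas

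$$\mathrm{CH}^n(X)/m\cong H^n_{\rm Nis}(X,\mathcal K_n(\mathbf Z/m)),\qquad \mathrm{CH}^n(X)/p^e\cong H^n_{\rm Nis}(X,\mathrm R^n\varepsilon_*\mathfrak T_e(n)).$$

Both theorems rest on the following result.

**Theorem C.** *Let X be strictly semistable, x ∈ Y and R = 𝒪ʰ_{X,x}. Let M be a homotopy invariant Nisnevich sheaf with transfers on smooth K-schemes. Then*

$$H^s_{\rm Nis}(\operatorname{Spec}R[1/\pi],M)=0\qquad\text{for all }s>0.$$

*Equivalently, Rˢj_\*M = 0 on X_Nis for s > 0.*

No resolution of singularities is used. The results are local for the étale or Nisnevich topology. We do not prove the Zariski-local statements, in particular part (2) of Sato's Conjecture 1.4.1; Theorem A(3) is its Nisnevich form. Theorem C is false for Zariski local rings (§6).

### Method

The strategy has a parallel in Nizioł's construction of logarithmic syntomic Chern classes [Ni]. She projects p-adic cohomology to the Nisnevich site, truncates it at the weight, and compares it with motivic cohomology of the locus where the log structure is trivial. There one has homotopy invariance and purity. The boundary is then treated one component at a time by Gysin sequences. Her argument uses, without proof, that Rj_\*Z/pᵉ(n) lies in degrees ≤ n.

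We prove this for all motivic coefficients, and then use Gysin sequences to restore the components of the special fibre. The new ingredient is that, near a crossing uv = b, the correspondence

$$(u,v)\longmapsto(\pm\sqrt u,\ \pm v\sqrt u)$$

acts as the identity on the groups in Theorem C. Iterating it moves the support of any class off the deepest stratum of Y. After that, the classical argument of Quillen and Gabber applies.

## 2. Local rings and transfers

Let Λ be the henselization of a smooth V-scheme at a point of its special fibre. Define

$$R_r(\Lambda)=\big(\Lambda[t_1,\dots,t_r]/(t_1\cdots t_r-\pi)\big)^h_{(\mathfrak m_\Lambda,t_1,\dots,t_r)}.$$

We call these *standard rings with r branches*. The ring R = R_r(Λ) is regular. The elements t₁,…,t_r are part of a regular system of parameters, and they generate a prime 𝔭 with R/𝔭 = Λ/π.

We will use the following universal property. Let Λ → C be a local homomorphism to a henselian local ring. Then local Λ-homomorphisms R → C correspond bijectively to r-tuples in 𝔪_C with product π.

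**Lemma 2.1.** *The ring 𝒪ʰ_{X,x} of Theorem C is standard.*

*Proof.* We may assume that X is smooth over S_r. Since S_r[1/t_r] ≅ S_{r−1} × G_m for r ≥ 2, we may also assume that every t_i vanishes at x.

Near x, choose an étale map X → S_r × A^d_V. Let x₀ be the image of x, and y₀ the image of x₀ in A^d_V. Then k(x₀) = k(y₀). Let Λ be the finite étale local extension of the henselization at y₀ with residue field k(x). Both 𝒪ʰ_{X,x} and R_r(Λ) are finite étale local extensions of the henselization at x₀ with residue field k(x). Hence they are isomorphic. ∎

Fix M as in Theorem C and s > 0. By Voevodsky's theorems, H = Hˢ_Nis(−,M) is a homotopy invariant presheaf with transfers on smooth K-schemes [MVW, 13.4, 13.8].

A standard ring R is the filtered colimit of the coordinate rings R_α of affine Nisnevich neighbourhoods. Put

$$H[R]=\varinjlim H(\operatorname{Spec}R_\alpha[1/\pi])=H^s_{\rm Nis}(\operatorname{Spec}R[1/\pi],M).$$

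We say that c ∈ H[R] *vanishes off f* if it restricts to zero on Spec R[1/πf].

For standard rings P and R, a *correspondence* will mean a finite free P-algebra C together with a V-homomorphism φ: R → C. For each α, the algebra C and the map R_α → C descend to some P_β. After inverting π, the fundamental cycle of the descended algebra defines a finite correspondence between smooth K-schemes. We obtain a map

$$C^*\colon H[R]\to H[P].$$

Fix an algebraic closure Ω of the fraction field of P. The *cycle* of C is the formal sum of the homomorphisms R → Ω given by the points of Spec(C ⊗_P Ω), counted with their lengths. The following properties hold.

- **(T1)** If P → P′ is a V-homomorphism of standard rings, then (C ⊗_P P′)\* is the composite of C\* with H[P] → H[P′].
- **(T2)** Any linear relation among cycles of correspondences holds among the maps C\*.
- **(T3)** If c vanishes off f, then C\*c vanishes off N_{C/P}(φ(f)).

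Property (T1) is the compatibility of flat cycles with base change [MVW, Appendix 1A]. Property (T2) holds because a finite correspondence from a connected smooth scheme is determined by its geometric generic fibre. For (T3), note that φ(f) is a unit wherever its norm is. Over that open set, the correspondence factors through Spec R[1/πf].

## 3. Proof of Theorem C

### 3.1. The square-root correspondence

Let R = R_r(Λ) with r ≥ 2, and fix indices i ≠ k. Write u = t_i, v = t_k and b = uv. Let B = R_{r−1}(Λ), with coordinates b and the t_l for l ≠ i,k. The universal property gives

$$R=\big(B[u,v]/(uv-b)\big)^h_{(\mathfrak m_B,u,v)}.$$

For N ≥ 1, the ring D_N = R[w]/(w^N−u) is finite and local over R, hence henselian. Make it a correspondence by the local B-homomorphism

$$\theta_N\colon R\to D_N,\qquad u\mapsto w,\quad v\mapsto vw^{N-1}.$$

Note that D₁\* is the identity.

**Proposition 3.1.** *Suppose H[P] = 0 for every standard ring P with r−1 branches. Then D_N\* is the identity of H[R] for every N ≥ 1.*

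*Proof.* Let P be the henselization of B[z₁,z₂] at (𝔪_B,z₁,z₂). Then P = R_{r−1}(Λ′), where Λ′ is the corresponding henselization of Λ[z₁,z₂]. So H[P] = 0. Put

$$C_N=P[T]/(T^{N+1}-z_1T^N-z_2T+b).$$

This algebra is finite free over P. It is local, because the polynomial reduces to T^{N+1}. The elements T and z₂+z₁T^{N−1}−T^N lie in its maximal ideal and have product b. Sending u and v to these elements defines a local B-homomorphism R → C_N. Thus C_N is a correspondence, and C_N\* = 0.

Now base change along the local B-homomorphism P → R given by z₁ ↦ v and z₂ ↦ u. The polynomial becomes

$$T^{N+1}-vT^N-uT+uv=(T-v)(T^N-u).$$

Its roots in Ω are distinct. A root τ gives a local B-homomorphism R → R[τ] ⊂ Ω with u ↦ τ and v ↦ b/τ. These values determine the homomorphism, since R[τ] is henselian local.

The root τ = v gives the automorphism γ of R that exchanges u and v. The other roots give the cycle of D_N. By (T1) and (T2),

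$$\gamma^*+D_N^*=0\quad\text{on }H[R].$$

This holds for every N, so D_N\* = D₁\* = id. ∎

Define the multiplicative map

$$\Theta_{ik}\colon R\to R,\qquad \Theta_{ik}(f)=N_{D_2/R}(\theta_2(f)).$$

Under the hypothesis of Proposition 3.1, (T3) gives:

$$\text{if }c\in H[R]\text{ vanishes off }f,\text{ then }c\text{ vanishes off }\Theta_{ik}(f).\tag{3.1}$$

### 3.2. Moving off the deepest stratum

The next lemma is an elementary relative of Hironaka's polyhedra game.

**Lemma 3.2.** *Let 0 ≠ f ∈ R. There are elements g, h ∈ R∖𝔭, a vector β ∈ Nʳ, and operators Θ₁,…,Θ_m of the form Θ_{ik} such that*

$$\Theta_m\cdots\Theta_1(gf)=t^\beta h.$$

*Proof.* **Step 1: a finite monomial expansion.** The ring R_𝔭 is regular with parameters t₁,…,t_r. Choose representatives for its residue field, with 0 representing 0, and expand f formally as Σ a_α t^α.

Let S be the set of minimal exponents occurring, for the coordinatewise order. It is nonempty, and it is finite by Dickson's lemma. Let 𝔞 ⊂ R_𝔭 be the ideal generated by the t^α with α ∈ S.

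The element f − Σ_{α∈S} a_α t^α lies in 𝔭𝔞 + 𝔭^N R_𝔭 for every N. By Krull's intersection theorem it lies in 𝔭𝔞. So f is a combination of the t^α, α ∈ S, whose coefficients are units of R_𝔭. After multiplying f by some g ∉ 𝔭, we may assume

$$f=\sum_{\alpha\in S}c_\alpha t^\alpha,\qquad c_\alpha\in R\setminus\mathfrak p.$$

**Step 2: ordering the exponents.** Let L_{ik} be the linear automorphism of Qʳ that replaces α_i by (α_i+α_k)/2 and fixes the other coordinates. It preserves the cone of nonnegative vectors.

Suppose δ ∈ Qʳ has δ_k > 0 and δ_i < 0. A high power of L_{ik} makes the i-th coordinate positive and changes nothing else. Hence any δ can be made either ≥ 0 or ≤ 0 by finitely many such maps. It stays so under further ones.

Apply this in turn to all differences of elements of S. We obtain a product L = L_m⋯L₁ of such maps for which L(S) is totally ordered. Choose α₀ ∈ S with Lα₀ least. Then

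$$L\alpha-L\alpha_0\ \text{ is nonnegative and nonzero for all }\alpha\in S\setminus\{\alpha_0\}.\tag{3.2}$$

Let Θ₁,…,Θ_m be the operators with the same indices as L₁,…,L_m.

**Step 3: computing the norm.** Let R⁺ be the integral closure of R in an algebraic closure of its fraction field. It is henselian local, since R is. Choose compatible 2-power roots of the t_l in R⁺. Let 𝔮 be a prime of R⁺ above 𝔭. It contains all these roots.

Let σ: R → R⁺ be a local Λ-homomorphism, and let ρ be a square root of σ(t_i). Define local Λ-homomorphisms σ⁺ and σ⁻ by

$$\sigma^\pm(t_i)=\pm\rho,\qquad \sigma^\pm(t_k)=\pm\rho\,\sigma(t_k),\qquad \sigma^\pm(t_l)=\sigma(t_l)\quad(l\ne i,k).$$

Norms commute with base change, so

$$\sigma(\Theta_{ik}f')=\sigma^+(f')\,\sigma^-(f')\qquad\text{for all }f'\in R.$$

Say that σ has *type* L′ if, for every α, σ(t^α) is a root of unity times t^{L′α}. In that case σ⁺ and σ⁻ have type L′L_{ik}. Starting from the inclusion R ⊂ R⁺, we see that Θ_m⋯Θ₁(f) is a product of 2^m elements σ(f), each with σ of type L.

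Such a σ sends 𝔭 into 𝔮. Since R = Λ+𝔭, it is congruent to the inclusion modulo 𝔮. In particular σ(c_{α₀}) ∉ 𝔮. By (3.2), σ(f) is t^{Lα₀} times an element of R⁺∖𝔮. Therefore

$$\Theta_m\cdots\Theta_1(f)=t^\beta h,\qquad \beta=2^mL\alpha_0,\quad h\in R^+\setminus\mathfrak q.$$

The vector β is integral, so h lies in the fraction field of R. Since R is normal, h ∈ R∖𝔭. ∎

### 3.3. Supports that do not contain the stratum

We use the following relative form of Gabber's presentation lemma.

**Presentation lemma** ([BK, Corollary 2.2]). *Let X → S be smooth and finitely presented, let Z ⊂ X be closed, and let x ∈ Z lie over o ∈ S. Assume that Z_o has positive codimension in X_o. After replacing X by a Nisnevich neighbourhood of x, there are a smooth S-scheme W and an étale map ψ: X → A¹_W such that ψ|_Z is a closed immersion, ψ(Z) is finite over W, and ψ⁻¹(ψ(Z)) = Z.*

**Lemma 3.3.** *Let R be a standard ring with r ≥ 1 branches. If c ∈ H[R] vanishes off some h ∉ 𝔭, then c = 0.*

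*Proof.* This is the standard argument of [CHK]. We may assume that h is not a unit.

Write R = 𝒪ʰ_{X,x}, with X smooth over S_r and x above the origin o. Replace X by a Nisnevich neighbourhood on which c and h are defined and c vanishes on (X∖Z)_K, where Z = V(h). The fibre X_o is cut out by t₁,…,t_r and is smooth. After shrinking X, it is irreducible. Since h ∉ 𝔭, Z_o has positive codimension in X_o.

Apply the presentation lemma and invert π. The scheme W_K is smooth over K. The class c lifts to cohomology with supports in Z_K. Excision gives

$$H^s_{Z_K}(X_K,M)\cong H^s_{\psi(Z)_K}(\mathbf A^1_{W_K},M)\cong H^s_{\psi(Z)_K}(\mathbf P^1_{W_K},M),$$

where the second isomorphism uses the finiteness of ψ(Z) over W.

Thus c is the pullback of a class c′ ∈ H(P¹_{W_K}) that vanishes along the section ∞. Homotopy invariance on P¹∖{0} shows that c′ vanishes along the section 1. Homotopy invariance on A¹ then shows that c′ vanishes on A¹_{W_K}. Hence c = 0. ∎

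### 3.4. Conclusion

By Lemma 2.1, it suffices to show that H[R_r(Λ)] = 0 for all r and Λ. We use induction on r.

Let c ∈ H[R]. Fields have no higher Nisnevich cohomology, so c vanishes off some f ≠ 0.

If r = 1, then 𝔭 = (π) and f = πᵃh with h ∉ 𝔭. Lemma 3.3 gives c = 0.

If r ≥ 2, the induction hypothesis makes (3.1) available. The class c vanishes off gf, so by Lemma 3.2 it vanishes off t^β h for some h ∉ 𝔭. Every t_l is a unit in R[1/π], so c vanishes off h. Lemma 3.3 gives c = 0. ∎

## 4. Restoring the special fibre

We now prove Theorem B and Theorem A(1). At points of X_K both are classical, so let R = R_r(Λ).

For disjoint subsets I, J ⊂ {1,…,r}, put

$$X(I,J)=\operatorname{Spec}\ \big(R/(t_i)_{i\in I}\big)\big[\,t_k^{-1}:k\in J\,\big].$$

These schemes are regular. We have X(∅,∅) = Spec R, and X(∅,{1,…,r}) is U = Spec R[1/π].

Consider four theories:

- **(K)** K-theory with Z/m-coefficients.
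- **(E)** Étale cohomology with coefficients μ_m^{⊗n}, where p ∤ m.
- **(M)** Integral motivic cohomology.
- **(Mp)** Motivic cohomology with Z/pᵉ-coefficients.

Each has a coniveau spectral sequence whose E₁-rows are its Gersten complexes. This follows from Quillen's localization theorem [Qu] for (K), Gabber's absolute purity [Fu] for (E), and Levine's localization theorem [Le] for (M) and (Mp).

For (M), the spectral sequence of a scheme T = X(I,J) is

$$E_1^{s,q}=\bigoplus_{y\in T^{(s)}}H^{q-s}(k(y),\mathbf Z(n-s))\ \Longrightarrow\ H^{s+q}(T,\mathbf Z(n)).\tag{4.1}$$

The rows with q > n vanish. The row q = n, which we call the *Milnor row*, is the Gersten complex of Milnor K-theory with its tame symbols [Zh, §2].

For each theory, let Aˢ(T) be the codimension s cohomology of the direct sum of all its Gersten complexes. For k ∉ I ∪ J, the scheme X(I∪{k},J) is a regular divisor in X(I,J), with complement X(I,J∪{k}). This gives the exact Gysin sequence

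$$A^{s-1}(X(I\cup\{k\},J))\to A^s(X(I,J))\to A^s(X(I,J\cup\{k\}))\xrightarrow{\ \partial\ }A^s(X(I\cup\{k\},J)).\tag{4.2}$$

**Lemma 4.1.** *For s > 0 we have Aˢ(U) = 0, and Aˢ(X(I,J)) = 0 whenever I ≠ ∅.*

*Proof.* On a smooth K-scheme, each Gersten complex is a flasque resolution of the Zariski sheaf M associated with the theory [Qu, Bl, CHK]. These sheaves are homotopy invariant Nisnevich sheaves with transfers. For (E), (M) and (Mp), see [MVW, Lectures 13 and 22]. For (K), they are homotopy sheaves of the orientable spectrum KGL/m, and so have transfers by [De].

The Zariski and Nisnevich cohomology of M agree [MVW, 13.9]. Passing to the limit, Aˢ(U) is a sum of groups Hˢ_Nis(U,M). These vanish by Theorem C.

For I ≠ ∅, the scheme X(I,∅) is a henselization of a smooth scheme over a field. So Gersten's conjecture holds for it. Induction on |J|, using (4.2), gives the claim for X(I,J). ∎

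**Lemma 4.2.** *The map*

$$\partial\colon A^0(X(I,J\cup\{k\}))\to A^0(X(I\cup\{k\},J))$$

*is surjective for (K), (E) and (Mp), and on the Milnor rows of (M).*

*Proof.* In case (M), we consider only the Milnor rows. Define *standard classes* in A⁰(X(I,J)) as follows.

- For (K) and (E), they are the products {t_{k₁}}⋯{t_{k_l}}·β, where k₁,…,k_l ∈ J and β is restricted from Spec R.
- For (M) and (Mp), they are the Milnor symbols with entries in R^× ∪ {t_k : k ∈ J}.

Every standard class on X(I∪{k},J) is, up to sign, the residue of a standard class on X(I,J∪{k}). To see this, take the same expression and multiply it by {t_k}. It therefore suffices to show that standard classes generate A⁰(X(I,J)) when I ≠ ∅.

The same observation and (4.2) reduce this, by induction on |J|, to J = ∅. Put R′ = R/(t_i)_{i∈I}. By Lemma 4.1, A⁰(Spec R′) is the value of the theory on R′. Units of R′ lift to units of R.

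For (M), the unramified Milnor K-groups of an equicharacteristic regular local ring are generated by symbols of units. This includes finite residue fields [Ke, Proposition 10 and Theorem 13].

For (Mp), the Geisser–Levine theorem [GeL] says that only the Milnor rows are nonzero in characteristic p. Also Hⁿ(R′,Z/pᵉ(n)) = Hⁿ(R′,Z(n))/pᵉ, because H^{n+1}(R′,Z(n)) = 0. So this case follows from (M).

For (K), we may assume that m is a prime power. If m = pᵉ, then K_q(κ;Z/pᵉ) = K^M_q(κ)/pᵉ for every field κ of characteristic p [GeL], and we are in case (Mp). If p ∤ m, then K_\*(R;Z/m) → K_\*(R′;Z/m) is bijective by Gabber's rigidity theorem [Ga].

For (E), both R and R′ have the cohomology of their common residue field. ∎

**Proof of Theorem B.** Take I = ∅ in (4.2), and use descending induction on J, starting from U. Lemma 4.1 gives

$$A^s(X(\emptyset,J))=0\qquad(s\ge2)\tag{4.3}$$

for all four theories.

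If A¹(X(∅,J∪{k})) vanishes in a given row, then A¹(X(∅,J)) is the cokernel of ∂ in that row. So Lemma 4.2 gives A¹(X(∅,J)) = 0 for (K), (E) and (Mp), and for the Milnor rows of (M).

Now take J = ∅. For (K), (E) and (Mp), the coniveau spectral sequence is concentrated in the column s = 0 from E₂ on. Hence the value of the theory on R is A⁰(Spec R), and the augmented Gersten complexes are exact. The assertion on Milnor K-theory is the statement for the Milnor rows of (M). ∎

**Proof of Theorem A(1).** Consider (4.1) for Spec R. A nonzero term with s+q > n must have q ≤ n. So either s ≥ 2, or s = 1 and q = n. The E₂-terms of the first kind vanish by (4.3). The term of the second kind lies in the Milnor row, and it vanishes by Theorem B. Thus

$$H^a(R,\mathbf Z(n))=0\qquad\text{for }a>n.$$

This is the Nisnevich statement. A strict henselization of a semistable scheme is a filtered colimit of henselizations of strictly semistable schemes along étale maps. The étale statement follows. ∎

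## 5. Comparison with Sato's complex

We recall the definition [Sa, §§3.2 and 4.2]. Let ν_Y^{n−1} be the kernel of the boundary map

$$\bigoplus_{y\in Y^{(0)}}i_{y*}W_e\Omega^{n-1}_{y,\log}\longrightarrow\bigoplus_{y\in Y^{(1)}}i_{y*}W_e\Omega^{n-2}_{y,\log}.$$

The tame symbols at the generic points of Y define a map σ: Rⁿj_\*μ_{pᵉ}^{⊗n} → ι_\*ν_Y^{n−1}. The complex 𝔗ₑ(n) is defined by the distinguished triangle

$$\iota_*\nu_Y^{n-1}[-n-1]\to\mathfrak T_e(n)\to\tau_{\le n}\mathrm Rj_*\mu_{p^e}^{\otimes n}\xrightarrow{\ \sigma\ }\iota_*\nu_Y^{n-1}[-n].\tag{5.1}$$

**Proof of Theorem A(2).** As in [Ge] and [Zh], we compare (5.1) with the localization triangle of [Le] on X_ét:

$$\iota_*\mathbf Z/p^e(n-1)_Y[-2]\to\mathbf Z/p^e(n)_X\to j_*\mathbf Z/p^e(n)_{X_K}.\tag{5.2}$$

Here j_\* is applied termwise. The middle term lies in degrees ≤ n by Theorem A(1).

*The third term.* It maps naturally to Rj_\*μ_{pᵉ}^{⊗n}. On the stalk at a strict henselization R, this map is

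$$H^a(R[1/\pi],\mathbf Z/p^e(n))\to H^a_{\text{ét}}(R[1/\pi],\mu_{p^e}^{\otimes n}).$$

It is bijective for a ≤ n by the Beilinson–Lichtenbaum theorem over K [Vo]. Its source vanishes for a > n, by Lemma 4.1 and the coniveau spectral sequence. So the third term is τ_{≤n}Rj_\*μ_{pᵉ}^{⊗n}.

*The first term.* The Geisser–Levine and Bloch–Gabber–Kato theorems identify Z/pᵉ(n−1)_Y with the Gersten complex of logarithmic de Rham–Witt sheaves, starting in degree n−1 [Zh, Theorem 1.1]. This identification holds on sections over every étale Y-scheme.

So the first term of (5.2) lies in degrees ≥ n+1, and its cohomology in degree n+1 is ι_\*ν_Y^{n−1}. It has no higher cohomology, because the other two terms lie in degrees ≤ n. Hence it is ι_\*ν_Y^{n−1}[−n−1].

*The connecting map.* A morphism from a complex in degrees ≤ n to ι_\*ν_Y^{n−1}[−n] is determined by its effect on the n-th cohomology sheaf. This effect can be computed at the generic points of Y. There it is the first differential of the Milnor row, which is the tame symbol up to a universal sign.

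Thus (5.2) is isomorphic to (5.1). ∎

**Proof of Theorem A(3).** The assertion is classical on X_K, so let R be a standard ring. Compare the sections of (5.2) over Spec R with its étale hypercohomology there.

For the first term, the comparison is bijective in degrees ≤ n+1, by the description just given. For the third term, it is bijective in degrees a ≤ n, since both sides equal Hᵃ_ét(R[1/π],μ_{pᵉ}^{⊗n}). The five lemma gives

$$H^a(R,\mathbf Z/p^e(n))\cong H^a_{\text{ét}}(R,\mathfrak T_e(n))\qquad(a\le n).$$

The left side vanishes for a > n by Theorem A(1). ∎

## 6. Theorem C requires henselization

Let p be odd, let V = Z_p, and let a ∈ V^× be a nonsquare. Consider

$$X=\operatorname{Spec}V[y,z]/\big(y(y-z^2+a)-p\big).$$

The special fibre has two geometrically irreducible components. They meet transversally in a single closed point x of degree 2.

Let K′ = Q_p(√a,√p), and let M be the Weil restriction of G_m from K′ to Q_p. Put U = Spec 𝒪_{X,x}[1/p]. Then H¹_Nis(U,M) = Pic(U_{K′}).

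The normal semilocal ring 𝒪_{X,x} ⊗ 𝒪_{K′} has two closed points. Each is an A₁-singularity with local class group Z/2. Adding the two local classes defines a homomorphism from the divisor class group to Z/2.

Each component of the special fibre is non-Cartier at both points, so it maps to 0. The homomorphism therefore factors through Pic(U_{K′}). The section y = √p, z = √a passes through exactly one of the two points and is non-Cartier there, so it maps to 1. Hence H¹_Nis(U,M) ≠ 0.

This example does not contradict the Zariski forms of Theorems A and B. It shows that they cannot be deduced from a vanishing theorem for all sheaves with transfers.
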